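\documentclass{amsart}
\usepackage{amsmath,amssymb,amsfonts}

\newtheorem{Theorem}{Theorem}
\newtheorem{Proposition}{Proposition}
\newtheorem{Lemma}{Lemma}
\newtheorem{Corollary}{Corollary}
\theoremstyle{definition}
\newtheorem{Question}{Question}
\newtheorem{Fact}{Fact}
\newtheorem{Example}{Example}

\newcommand{\bR}{\mathbb R}
\newcommand{\bC}{\mathbb C}
\newcommand{\bZ}{\mathbb Z}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\sys}{sys}
\DeclareMathOperator{\inj}{inj}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\sign}{sign}

\title{On the Volumes of Margulis Tubes in Bounded Negative Curvature}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
  Gromov showed in 1978 that in a manifold of dimension $n\ge4$ with
  curvature $-1\le K<0$, the Margulis tube around a short closed geodesic
  has large volume. We determine how large: the least volume of a tube with
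  core length $\ell$ has order $(\log 1/\ell)^{\lfloor n/2\rfloor-1}$. We
  deduce bounds for the systole and the spectral gap of closed manifolds,
  and show that the polynomial systole bound known in constant curvature
  fails in this setting.
\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

This paper answers the following question, which is left open by Gromov's
1978 work on manifolds of negative curvature \cite{Gromov}.

\begin{Question}\label{q:tube}
  Let $M$ be a complete Riemannian manifold of dimension $n\ge4$ with
  sectional curvature $-1\le K<0$, and let $T\subset M$ be the Margulis
  tube around a closed geodesic of length $\ell$. How small can the volume
  of $T$ be as $\ell\to0$?
\end{Question}

It has a global counterpart. For a closed connected manifold $M$, let
$\sys(M)$ be the length of a shortest closed geodesic, $h(M)$ the Cheeger
constant, and $\lambda_1(M)$ the first positive eigenvalue of the
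Laplacian.

\begin{Question}\label{q:closed}
  If $n\ge4$ and $-1\le K<0$, how small can these three numbers be in terms
  of $\vol(M)$?
\end{Question}

In both questions the curvature may come arbitrarily close to $0$.

Our reference for the thick-thin decomposition is \cite{BGS}. Fix a
Margulis constant $\eps=\eps(n)\le1$. Let $X$ be the universal cover of
$M$, and let $\gamma$ be the deck transformation of a primitive closed
geodesic of length $\ell<\eps$. Put
\[
  D(x)=\min_{k\ne0}d(x,\gamma^kx),\qquad
  T=\{x\in X: D(x)<\eps\}/\langle\gamma\rangle .
\]
The set $T$ embeds in $M$ and is called the \emph{Margulis tube} of the
geodesic. We write $v_n(\ell)$ for the infimum of $\vol(T)$ over all tubes
as in Question~\ref{q:tube}. Throughout,
\[
  b=\lfloor n/2\rfloor-1,
\]
and $c,C$ are positive constants which depend only on $n$ and may change
from line to line.

\medskip

The growth of $v_n(\ell)$ separates dimensions $n\ge4$ from dimension $3$,
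where Dehn filling produces arbitrarily short geodesics in bounded volume.
It underlies Gromov's theorem that for $n\ge4$ there are only finitely many
closed manifolds with $-1\le K<0$ and bounded volume, up to diffeomorphism.
Gromov bounds the volume of a tube from below by a power of its radius.
This gives his inequality $\vol(M)\ge c\diam(M)^{q}$, with $q=1$ for
$n\ge8$ and $q=1/3$ for $4\le n\le7$.

Such bounds are proved by counting normal rays that the holonomy keeps
apart. For a generic holonomy the orbit closures on the unit normal sphere
form a $b$-dimensional family. In a flat tube of radius $r$ they can be
told apart at angular scale $1/r$. In variable curvature this is no longer
clear, since rays that start at different points of the core can be bent
towards each other. The recent preprint \cite[\S5]{NPC} carries out the
count at scale $r^{-1/2}$, which corresponds to the exponent $b/2$.

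In constant curvature the volume of a tube is at least a positive power of
$1/\ell$, see Buser \cite{Buser} and Reznikov \cite{Reznikov}. Thus
$\sys(M)\ge c\vol(M)^{-C}$ for closed hyperbolic manifolds of dimension
$n\ge4$. The examples of Belolipetsky and Thomson \cite{BT} show that a
power is the correct form of this bound. As for the spectrum, Schoen
\cite{Schoen} proved a lower bound of order $\vol(M)^{-2}$ for
$\lambda_1(M)$ when the curvature is bounded away from $0$. Without that
assumption, Buser, Colbois and Dodziuk \cite{BCD} bounded $\lambda_1(M)$
from below in terms of the volume.

\medskip

Here is the answer to Question~\ref{q:tube}.

\begin{Theorem}\label{thm:main}
  For every $n\ge4$ and all sufficiently small $\ell$,
  \[
    c\,(\log 1/\ell)^{\lfloor n/2\rfloor-1}\ \le\ v_n(\ell)\ \le\
    C\,(\log 1/\ell)^{\lfloor n/2\rfloor-1}.
  \]
\end{Theorem}

The proof shows that a tube of inner radius $r$ has volume at least of
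order $r^b$, as it would in the flat case. This has the following
consequences for Question~\ref{q:closed}.

\begin{Theorem}\label{thm:closed}
  If $M$ is closed, $n\ge4$ and $-1\le K<0$, then
  \[
    \sys(M)\ge\exp\bigl(-C\vol(M)^{1/b}\bigr),\qquad
    h(M)\ge\frac{c}{\vol(M)},\qquad
    \lambda_1(M)\ge\frac{c}{\vol(M)^2}.
  \]
\end{Theorem}

The last two bounds have the optimal order. This is seen from cyclic covers
of a closed hyperbolic manifold with positive first Betti number
\cite{Millson}. The first bound cannot be replaced by a polynomial one, and
its exponent is correct up to an absolute constant factor:

\begin{Theorem}\label{thm:example}
  For every $n\ge4$ there are closed $n$-manifolds $M$ of arbitrarily large
  volume with $-1\le K<0$ and
  $\sys(M)\le\exp\bigl(-c\vol(M)^{1/(4n-4)}\bigr)$.
\end{Theorem}

\section{Proofs of the theorems}

We begin with the results that we quote. The first two Facts are standard,
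see \cite{BGS}. We write $\log_p$ for the inverse of $\exp_p$.

\begin{Fact}\label{fact:comparison}
  On $X$, displacement functions and distance functions to convex sets are
  convex. Projections to closed convex sets and the maps $\log_p$ are
  $1$-Lipschitz. Balls have at least Euclidean volume. Since $|K|\le1$, a
  Jacobi field along a unit speed geodesic satisfies
  $|J(s)|\le|J(0)|\cosh s+|J'(0)|\sinh s$, and the covariant derivative of
  the vector field $p\mapsto\log_px$ has norm at most $1+d(p,x)$.
\end{Fact}

\begin{Fact}\label{fact:margulis}
  The function $D$ is $2$-Lipschitz. It is strictly increasing and
  unbounded on every ray normal to the axis of $\gamma$. The tube $T$ is a
  component of $\{\inj<\eps/2\}\subset M$, and $D=2\inj$ on $T$. If $M$ is
  closed, all components of this set are tubes, and $\vol(M)\ge c$.
\end{Fact}

The third is a case of a theorem of Liokumovich, Lishak, Nabutovsky and
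Rotman \cite{LLNR}, which had been conjectured by Guth. A short proof is in
Papasoglu \cite[\S2]{Papasoglu}.

\begin{Fact}\label{fact:width}
  There is an absolute constant $\kappa>0$ with the following property. If
  a compact metric space is covered by balls with radii $r_j$ such that
  $\sum r_j^2\le\kappa R^2$, then it has a continuous map to a finite graph
  with all fibers of diameter at most $R$.
\end{Fact}

Pulling back the open stars of a fine subdivision of the graph, we get a
finite open cover by sets of diameter at most $2R$ in which no point is
covered three times.

\medskip

Let $\xi(t)$ be the axis of $\gamma$, with unit speed. We identify its
normal spaces with $\bR^{n-1}$ by parallel transport, and use the
coordinates $E(t,y)=\exp_{\xi(t)}y$ on $X$. The functions $t$ and $|y|$ are
$1$-Lipschitz. Let $\Sigma_r=\{|y|=r\}\subset X$, and let
$S\subset\bR^{n-1}$ be the unit sphere.

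Put $g=\gamma^2$ and $m=\lfloor(n-1)/2\rfloor$, so that $m+b=n-2$. Then
$gE(t,y)=E(t+2\ell,Ay)$, where $A$ is the square of an orthogonal matrix.
Hence there are orthogonal coordinates $z_1,\dots,z_m\in\bC$ on
$\bR^{n-1}$, and one more coordinate $z_0\in\bR$ if $n$ is even, such that
\[
  A(z_0,z_1,\dots,z_m)=(z_0,\chi_1z_1,\dots,\chi_mz_m),\qquad|\chi_i|=1 .
\]
\emph{For odd $n$, all entries with subscript $0$ in such tuples are to be
omitted.} In both cases the tuples have $b+1$ entries.

\begin{Lemma}\label{lem:angle}
  If $|y|=|y'|=s\ge2$, then
  \[
    |y-y'|\le d\bigl(E(t,y),E(t',y')\bigr)+2s|t-t'|.
  \]
\end{Lemma}

\begin{proof}
  This is trivial if $|t-t'|\ge1$. Otherwise, let $w(\tau)$ be the vector
  $\log_{\xi(\tau)}E(t',y')$, written in a parallel frame. Then $w(t')=y'$.
  By Fact~\ref{fact:comparison} we have
  $|w(t)-y|\le d(E(t,y),E(t',y'))$, and $|w'|\le s+2\le2s$ between $t$ and
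  $t'$.
\end{proof}

All our lower bounds come from the next statement.

\begin{Proposition}\label{prop:cover}
  Let $r\ge4$. If $\Sigma_r$ is covered by the $\langle g\rangle$-translates
  of $N$ unit balls, then $N\ge cr^b$.
\end{Proposition}

Let us explain the idea. In the flat case one uses the invariant map
\[
  \mu\colon S\to\bR^{b+1},\qquad \mu(u)=(z_0,|z_1|,\dots,|z_m|).
\]
It has a $b$-dimensional image, and $\mu(y/r)$ varies by $O(1/r)$ on a unit
ball. In variable curvature the second property may fail, because of the
last term in Lemma~\ref{lem:angle}. So we replace $\mu$ by a map $f$ built
from displacement functions. This map does vary slowly, but now it is not
clear that its image is large. If $N$ is small, $f$ misses most directions
in $\bR^{b+1}$. A homotopy from $\mu$ to $f$ then makes a fiber of $\mu$,
which is a torus, bound. By Fact~\ref{fact:width} the bounding set is close
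to a graph modulo $g$. This will allow us to extend the angular coordinates
of the torus over it, which is impossible.

\begin{proof}[Proof of Proposition~\ref{prop:cover}]
  Suppose that $N\le\eta r^b$. We derive a contradiction when
  $\eta=\eta(n)>0$ is small. The constants $C$ below do not depend on
  $\eta$.

  \smallskip
  \emph{Step 1. The map $f$.} For $1\le i\le m$ and $x\in X$ put
  \[
    f_i(x)=\min\Bigl\{1,\ \inf_{k\,:\,|\chi_i^k-1|\ge1}
    \frac{d(x,g^kx)+4r\ell|k|}{r}\Bigr\},
  \]
  where $\inf\emptyset=\infty$. These functions are $g$-invariant and
  $(2/r)$-Lipschitz. Lemma~\ref{lem:angle}, applied to $x$ and $g^kx$,
  gives
  \begin{equation}\label{eq:dominate}
    f_i\bigl(E(t,su)\bigr)\ge\frac sr\,|z_i(u)|
    \qquad(u\in S,\ r/2\le s\le r).
  \end{equation}
  If $n$ is even, we also put
  \[
    f_0=\sign(z_0)\,\varphi,\qquad
    \varphi=\max\{0,\ \tfrac12-f_1-\dots-f_m\}.
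  \]
  By \eqref{eq:dominate}, $\varphi$ vanishes at all points of the shell
  $\{r/2\le|y|\le r\}$ where $z_0=0$. Two points of $\Sigma_r$ at distance
  at most $r$ are joined by a geodesic inside this shell. If $z_0$ has
  different signs at the ends, then $\varphi$ vanishes somewhere on the
  geodesic. As $f_0$ is also bounded, it is $(C/r)$-Lipschitz on
  $\Sigma_r$ for the metric $d$.

  Thus $f=(f_0,f_1,\dots,f_m)\colon\Sigma_r\to\bR^{b+1}$ is bounded,
  $g$-invariant and $(C/r)$-Lipschitz. Moreover $|f|_1\ge1/2$, where
  $|\cdot|_1$ is the sum of the absolute values of the coordinates. For
  even $n$ this follows from the definition of $f_0$, and for odd $n$ from
  \eqref{eq:dominate}. For $u\in S$ we write $x_u=E(0,ru)$ and
  $f(u)=f(x_u)$.

  \smallskip
  \emph{Step 2. A pseudometric on $S$.} For $u,v\in S$ and $k\in\bZ$ put
  \[
    \delta(u,v;k)=d(g^kx_u,x_v)+4r\ell|k|,\qquad
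    \rho(u,v)=\min_k\delta(u,v;k).
  \]
  We have $\delta(v,u;-k)=\delta(u,v;k)$ and
  $\delta(u,w;k+k')\le\delta(u,v;k)+\delta(v,w;k')$. So $\rho$ is a
  continuous pseudometric. By Lemma~\ref{lem:angle},
  \begin{equation}\label{eq:rotate}
    |A^ku-v|\le\delta(u,v;k)/r .
  \end{equation}
  Hence both $\mu$ and $f$ are $(C/r)$-Lipschitz on $(S,\rho)$.

  Taking arguments in $(-\pi,\pi]$, we claim that for $1\le i\le m$
  \begin{equation}\label{eq:loop}
    f_i(u)\,|\arg\chi_i^k|\le\pi\,\delta(u,u;k)/r .
  \end{equation}
  Indeed, if $\beta=|\arg\chi_i^k|>0$, choose an integer $j\ge1$ with
  $\pi/3\le j\beta\le\pi$. Then $|\chi_i^{jk}-1|\ge1$, and so
  $rf_i(u)\le\delta(u,u;jk)\le(\pi/\beta)\,\delta(u,u;k)$.

  Next, $S$ is a union of at most $3rN$ sets of $\rho$-diameter at most
  $4$, which we call \emph{pieces}. To see this, cut each of the $N$ balls
  into at most $3r$ slices on which $t$ varies by at most $1/r$. For every
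  $u$, some point $g^kx_u$ lies in one of the slices. If $g^kx_u$ and
  $g^{k'}x_v$ lie in the same slice, then $2\ell|k-k'|\le1/r$, and so
  $\delta(u,v;k-k')\le4$.

  \smallskip
  \emph{Step 3. A thin level set.} The vectors $\mu(u)$ and $f(u)$ lie in a
  common closed orthant. So $H_\tau=(1-\tau)\mu+\tau f$ satisfies
  $|H_\tau|_1\ge1/2$ for $\tau\in[0,1]$. The homotopy
  \[
    F\colon S\times[0,1]\to\{|\cdot|_1=1\},\qquad
    F_\tau=H_\tau/|H_\tau|_1,
  \]
  is $(C/r)$-Lipschitz with respect to $\rho$ and $C$-Lipschitz in $\tau$.
  Choose $p$ uniformly at random in the $b$-dimensional simplex
  \[
    \Bigl\{p\in\bR^{b+1}:\ \sum p_i=1,\ \ p_i>\frac1{2b+2}
    \text{ for all }i\Bigr\},
  \]
  and consider the compact sets
  \[
    Y=F_0^{-1}(p)\ \subset\ Z=\{u\in S: F_\tau(u)=p
    \text{ for some }\tau\}.
  \]

  A ball of radius $C/r$ contains $p$ with probability at most $Cr^{-b}$.
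  The set $F_1(S)$ is covered by $N$ such balls, by Step~1. So
  $p\in F_1(S)$ with probability at most $C\eta$. For a piece $P$, the set
  $F_0(P)$ is covered by one such ball, and $F(P\times[0,1])$ by
  $\lceil r\rceil$ of them. There are at most $3\eta r^{b+1}$ pieces. By
  Markov's inequality we can therefore fix $p$ so that
  \begin{enumerate}
  \item[(a)] $p\notin F_1(S)$;
  \item[(b)] at most $C\eta r$ pieces meet $Y$;
  \item[(c)] at most $C\eta r^2$ pieces meet $Z$.
  \end{enumerate}

  Put $a=1/(4b+4)$. By \eqref{eq:dominate}, the $i$-th coordinate of
  $H_\tau$ is at most $f_i$ for $1\le i\le m$. Hence
  \begin{equation}\label{eq:free}
    f_i\ge a\ \text{ on } Z\qquad(1\le i\le m).
  \end{equation}
  The set $Y=\mu^{-1}(p/|p|)$ is a torus on which each $|z_i|$ is a
  constant, at least $a$. The functions $\zeta_i=z_i/|z_i|$, $1\le i\le m$,
  give a diffeomorphism $Y\to(S^1)^m$. Since $Y$ is connected, (b) shows
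  that its $\rho$-diameter is at most $C\eta r$.

  By (c), Fact~\ref{fact:width} applies to the metric quotient of
  $(Z,\rho)$ with $R=C\sqrt\eta\,r$. In the resulting open cover of $Z$, we
  merge all members that meet $Y$ into a single set $U_0$. We get an open
  cover $U_0,U_1,\dots,U_q$ of $Z$ by nonempty sets such that no point lies
  in three of them, only $U_0$ meets $Y$, and all of them have
  $\rho$-diameter less than $\omega=C\sqrt\eta\,r$. We take $\eta$ so small
  that
  \[
    \theta:=\frac{4\pi\omega}{ar}<\frac{\pi}{10}.
  \]

  \smallskip
  \emph{Step 4. Extending the angles.} Fix $i\in\{1,\dots,m\}$. We
  construct a continuous map $\Psi_i\colon Z\to S^1$ whose restriction to
  $Y$ is homotopic to $\zeta_i$.

  Choose points $u_j\in U_j$, with $u_0\in Y$. By \eqref{eq:loop} and
  \eqref{eq:free},
  \begin{equation}\label{eq:small}
    \delta(u_j,u_j;k)<4\omega\quad\Longrightarrow\quad
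    |\arg\chi_i^k|\le\theta .
  \end{equation}
  For $u\in U_j$, call $k$ \emph{admissible} for $(j,u)$ if
  $\delta(u_j,u;k)<\omega$. Admissible integers exist. By
  \eqref{eq:small}, the angle between any two of the corresponding numbers
  $\chi_i^k$ is at most $\theta$. So the finite sum
  \[
    \sum_k\max\{0,\ \omega-\delta(u_j,u;k)\}\,\chi_i^k
  \]
  is nonzero. Dividing it by its absolute value, we get a continuous
  function $\psi_j\colon U_j\to S^1$. The angle between $\psi_j(u)$ and
  $\chi_i^k$ is at most $\theta$ for every admissible $k$.

  Let $u,v\in U_j\cap U_l$, and let $k_1,k_2,k_3,k_4$ be admissible for
  $(j,u)$, $(l,u)$, $(l,v)$, $(j,v)$ respectively. Then
  $\delta(u_j,u_j;k_1-k_2+k_3-k_4)<4\omega$. By \eqref{eq:small}, the angle
  between the values of $\psi_l/\psi_j$ at $u$ and at $v$ is at most
  $5\theta<\pi/2$. Therefore
  $\psi_l=\psi_j\exp(\sqrt{-1}\,\beta_{jl})$ on $U_j\cap U_l$, for
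  continuous real functions $\beta_{jl}=-\beta_{lj}$. Let $(\phi_j)$ be a
  partition of unity subordinate to the cover, and put
  \[
    \Psi_i=\psi_j\exp\Bigl(\sqrt{-1}\sum_l\phi_l\,\beta_{jl}\Bigr)
    \quad\text{on }U_j .
  \]
  For $j\ne l$ we have $\phi_j+\phi_l=1$ on $U_j\cap U_l$, because there
  are no triple intersections. So these formulas agree on the overlaps.

  On $Y$ we have $\Psi_i=\psi_0$. If $u\in Y$ and $k$ is admissible for
  $(0,u)$, then \eqref{eq:rotate} gives
  $|\chi_i^k\zeta_i(u_0)-\zeta_i(u)|\le\omega/(ar)$. So the angle between
  $\Psi_i(u)\zeta_i(u_0)$ and $\zeta_i(u)$ is at most $2\theta$. Thus
  $\Psi_i|_Y$ is homotopic to $\zeta_i$.

  \smallskip
  \emph{Step 5. The contradiction.} The map
  $\Psi=(\Psi_1,\dots,\Psi_m)\colon Z\to(S^1)^m$ has degree $\pm1$ on $Y$.
  It extends continuously to an open neighborhood $O$ of $Z$ in $S$. By
  (a), $F$ misses $p$ on the compact set
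  $\bigl((S\setminus O)\times[0,1]\bigr)\cup\bigl(S\times\{1\}\bigr)$.
  The target of $F$ is a smooth $b$-manifold near $p$. The map $F_0$ is
  smooth near $Y$ and has $p$ as a regular value. So after a small
  perturbation of $F$ that keeps $F_0$ fixed, $F^{-1}(p)$ is a compact
  manifold in $O\times[0,1)$ with boundary $Y\times\{0\}$. The map
  $\Psi|_Y$ extends over this manifold, so its degree is even. This
  contradiction proves the Proposition.
\end{proof}

To pass from covering numbers to volume we move outwards along normal rays,
as in \cite{Gromov}.

\begin{Corollary}\label{cor:radius}
  If $r\ge4$ and $D\le\eps/2$ on $\Sigma_r$, then $\vol(T)\ge cr^b$.
\end{Corollary}

\begin{proof}
  Take a maximal subset of $\Sigma_r/\langle\gamma\rangle$ that is
  $1$-separated in $X/\langle\gamma\rangle$, and let $N'$ be its size. Then
  $\Sigma_r$ is covered by the $\langle g\rangle$-translates of $2N'$ unit
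  balls, so $N'\ge cr^b$. Move each of these points outwards along its
  normal ray until $D=\eps/2$. The new points are still $1$-separated,
  because the projection to the convex set $\{|y|\le r\}$ is $1$-Lipschitz
  and commutes with $\gamma$. The open balls of radius $\eps/4$ around them
  are embedded, disjoint and contained in $T$. Each has volume at least $c$.
\end{proof}

\begin{proof}[Proof of the lower bound in Theorem~\ref{thm:main}]
  We estimate the radius by the usual box principle argument, cf.\
  \cite{Buser,Reznikov}. Let $Q=\lceil20e^r/\eps\rceil$. By Dirichlet's
  theorem there is an integer $1\le k\le Q^m$ with
  $|\arg\chi_i^k|\le2\pi/Q$ for all $i$. Then $A^k$ moves every point of
  $S$ by an angle at most $\pi^2/Q$. By the Jacobi field estimate, for
  $x\in\Sigma_r$ we get
  \[
    D(x)\le d(x,g^kx)\le2k\ell\cosh r+\frac{\pi^2}{Q}\sinh r
    \le C\ell e^{(m+1)r}+\frac\eps4 .
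  \]
  So for small $\ell$, Corollary~\ref{cor:radius} applies with
  $r=\frac1{m+1}\log(1/\ell)-C$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:closed}]
  Put $V=\vol(M)$. The bound on the systole follows from the lower bound
  just proved and from $V\ge c$. For the other two, we show that every
  smooth function $\phi$ on $M$ satisfies
  \begin{equation}\label{eq:poincare}
    \inf_{t\in\bR}\int_M|\phi-t|\le CV\int_M|\nabla\phi| .
  \end{equation}
  This says that $h(M)\ge1/(CV)$, and $\lambda_1\ge h^2/4$ by
  \cite{Cheeger}. As in \cite{BCD}, we treat the thick part and the tubes
  separately.

  Consider a tube $T$ with core length less than $\eps/2$. For a unit
  normal vector $\nu$ of the core, let $R(\nu)$ be the distance along the
  ray of $\nu$ at which $D=\eps/2$. This is a continuous function on a
  connected space. Since $b\ge1$, Corollary~\ref{cor:radius} gives
  $\min R\le CV$. Every integer between $\min R$ and $\max R$ is a value of
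  $R$, and the corresponding points are centers of disjoint embedded
  $\eps/4$-balls in $T$. Hence
  \begin{equation}\label{eq:depth}
    \max R\le CV .
  \end{equation}

  The set $M_+=\{\inj\ge\eps/4\}$ is connected, because the components of
  its complement have connected boundaries. Choose a maximal
  $\eps/20$-separated subset of $M_+$, and let $B_1,B_2,\dots$ be the balls
  of radius $\eps/5$ around its points. They cover $M_+$, have bounded
  overlap, and are uniformly bi-Lipschitz to a Euclidean ball. So
  $\int_{B_j}|\phi-t_j|\le C\int_{B_j}|\nabla\phi|$, where $t_j$ is the
  mean of $\phi$ on $B_j$. If the centers of $B_j$ and $B_l$ are within
  $\eps/10$, it follows that
  $|t_j-t_l|\le C\int_{B_j\cup B_l}|\nabla\phi|$. Any two of the balls are
  joined by a chain of such steps without repetitions. Thus
  $|t_j-t_1|\le C\int_M|\nabla\phi|$ for all $j$. We may assume that
  $t_1=0$. Summing over the balls, for every function $w\ge0$ on $M_+$ we
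  obtain
  \begin{equation}\label{eq:weight}
    \int_{M_+}|\phi|\,w\le
    C\Bigl(\sup w+\int_{M_+}w\Bigr)\int_M|\nabla\phi| .
  \end{equation}
  Taking $w=1$ gives the required bound for $\int_{M_+}|\phi|$.

  In a tube, write the volume element as $J(s,\nu)\,ds\,d\nu$, where $s$ is
  the distance to the core. Since $s$ is convex, $J$ is nondecreasing in
  $s$. Put $\eps'=\eps/8$. The collar $R(\nu)\le s\le R(\nu)+\eps'$ lies in
  $T\cap M_+$. On it define
  \[
    w(s,\nu)=\frac1{\eps'J(s,\nu)}\int_0^{R(\nu)}J(s',\nu)\,ds' .
  \]
  Along a ray we have
  $|\phi(s)|\le|\phi(s')|+\int_s^{R+\eps'}|\nabla\phi|$ for
  $s\le R\le s'\le R+\eps'$. Averaging in $s'$ and integrating against
  $J\,ds$, we get
  \[
    \int_0^{R}|\phi|\,J\,ds\le\int_R^{R+\eps'}|\phi|\,wJ\,ds
    +R\int_0^{R+\eps'}|\nabla\phi|\,J\,ds .
  \]
  Now integrate over $\nu$ and sum over the tubes, extending $w$ by zero
  outside the collars. We have $\sup w\le CV$ by \eqref{eq:depth}, and
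  $\int w=\vol(M\setminus M_+)\le V$. So \eqref{eq:depth} and
  \eqref{eq:weight} give \eqref{eq:poincare}.
\end{proof}

It remains to construct the examples. Both use the same model. In polar
coordinates $y=su$ on $\bR^{n-1}$, consider a metric
$ds^2+\sigma(s)^2du^2+\varphi(s)^2dt^2$ on $\bR^{n-1}\times\bR$. Its
sectional curvatures lie between the least and the greatest of
\begin{equation}\label{eq:curv}
  -\frac{\sigma''}{\sigma},\qquad-\frac{\varphi''}{\varphi},\qquad
  -\frac{\sigma'\varphi'}{\sigma\varphi},\qquad
  \frac{1-\sigma'^2}{\sigma^2}.
\end{equation}
For $0<\alpha\le1$, let $X_\alpha$ be the complete smooth manifold given by
\[
  \sigma(s)=\sigma_\alpha(s)=(1-\alpha)s+\alpha\sinh s,\qquad
  \varphi(s)=\cosh s .
\]
For $s>0$ we have $0<\sigma''\le\sigma$. By integration this gives
$0<\sigma'^2-1\le\sigma^2$ and $0<\sigma'/\sigma\le\coth s$. As $s\to0$,
each expression in \eqref{eq:curv} tends to $-\alpha$ or $-1$. Hence
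$-1\le K<0$ on $X_\alpha$.

\begin{Example}\label{ex:tube}
  Let $\ell$ be small, take $\alpha=\ell$, and let
  $(\theta_1,\dots,\theta_m)\in(\bR/\bZ)^m$. Let $B$ be the rotation of
  $\bR^{n-1}$ that turns the coordinate $z_i$ by the angle $2\pi\theta_i$
  and fixes $z_0$. Put $\gamma(y,t)=(By,t+\ell)$ and
  $M=X_\alpha/\langle\gamma\rangle$. The circle $y=0$ is a primitive closed
  geodesic of length $\ell$. Let $T$ be its tube.
\end{Example}

Put $R=\log(1/\ell)+2$. We show that $\vol(T)\le CR^b$ for a suitable
choice of the $\theta_i$. This will finish the proof of
Theorem~\ref{thm:main}. Below, $\|\cdot\|$ is the distance to the nearest
integer.

1) Suppose that $\gamma^k$, $k\ge1$, moves $(y,t)$ by less than
$\eps\le1$. Along a path of length $1$ the function $\cosh s$ changes by a
factor at most $e$. Also, the projection to Euclidean $\bR^{n-1}$ is
$1$-Lipschitz, since $\sigma(s)\ge s$. So $y$ lies in
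\[
  T_k=\bigl\{y:\ k\ell e^{|y|}\le6,\ \
  |z_i|\,\|k\theta_i\|\le1\text{ for }1\le i\le m\bigr\}.
\]
On these sets $s=|y|\le R$ and $\sigma(s)\le4s$. Hence
$\vol(T)\le C\int_{\bigcup T_k}\ell e^{|y|}\,dy$.

2) For $k>R^m$, the set $T_k$ lies in the ball
$W=\{\ell e^{|y|}\le6R^{-m}\}$. For small $\ell$ the radius of $W$ is
between $R/2$ and $R$. The integral over $W$ is at most
$CR^{n-2-m}=CR^b$.

3) Let $k\le R^m$, and put $P_k=\prod_i\min\{R,\|k\theta_i\|^{-1}\}$. The
set $T_k$ is star-shaped and has Euclidean volume at most
$CR^{n-1-2m}P_k^2$. So its intersection with any sphere $|y|=s\ge R/2$ has
area at most $CR^{n-2-2m}P_k^2$. Integrating in $s$, we see that
$T_k\setminus W$ contributes at most $CR^{b-m}P_k^2/k$. It is thus enough
to find $\theta_i$ with $\sum_{k\le R^m}P_k^2/k\le CR^m$.

4) Choose the $\theta_i$ independently and uniformly. We have
$\int_0^1\min\{R,\|x\|^{-1}\}^{3/2}dx\le6R^{1/2}$, and the function
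$x^{3/4}$ is subadditive. Therefore
\[
  \mathbb E\Bigl[\Bigl(\sum_{k\le R^m}P_k^2/k\Bigr)^{3/4}\Bigr]
  \le(6R^{1/2})^m\sum_{k\le R^m}k^{-3/4}\le CR^{3m/4}.
\]
So the required $\theta_i$ exist, and Theorem~\ref{thm:main} is proved.

\medskip

For Theorem~\ref{thm:example} we insert $X_\alpha$ into a closed hyperbolic
manifold with a wide tube. Such manifolds come from a standard congruence
argument, cf.\ \cite{Millson,BT}.

\begin{Example}\label{ex:closed}
  Let $\Gamma$ be a torsion-free subgroup of finite index in the cocompact
  lattice of $\mathrm{SO}_0(n,1)$ defined by the form
  $-\sqrt2x_0^2+x_1^2+\dots+x_n^2$ over $\bZ[\sqrt2]$. The plane
  $\Pi=\{x_2=\dots=x_n=0\}$ defines a geodesic $\xi\subset\mathbb H^n$. Its
  stabilizer in $\Gamma$ is an infinite cyclic group
  $\langle\gamma_0\rangle$; let $\ell_0$ be the translation length of
  $\gamma_0$. For a prime $p$ that is inert in $\bZ[\sqrt2]$, let
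  $\Gamma_p\subset\Gamma$ be the stabilizer of $\Pi$ modulo $p$. Put
  $M_p=\mathbb H^n/\Gamma_p$.
\end{Example}

1) The index of $\Gamma_p$ is at most the number of planes in
$\mathbb F_{p^2}^{n+1}$. So $\vol(M_p)\le Cp^{4n-4}$. Note that
$\gamma_0\in\Gamma_p$.

2) Let $\gamma\in\Gamma_p\setminus\langle\gamma_0\rangle$, and fix
$o\in\xi$. After multiplying $\gamma$ on both sides by powers of
$\gamma_0$, we have $d(o,\gamma o)\le d(\xi,\gamma\xi)+2\ell_0$. Then the
entries of $\gamma$ are at most $Ce^{d(\xi,\gamma\xi)}$ in absolute value.
Since $\gamma$ preserves $\Pi$ modulo $p$ but $\gamma\Pi\ne\Pi$, some entry
is a nonzero multiple of $p$. Its norm is at least $p^2$ in absolute value.
Its Galois conjugate is bounded, because the conjugate form is definite.
Hence $d(\xi,\gamma\xi)\ge2\log p-C$. So the closed geodesic
$\xi/\langle\gamma_0\rangle$ has an embedded tubular neighborhood of radius
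$R=\log p-C$ in $M_p$, with the metric
$ds^2+\sinh^2\!s\,du^2+\cosh^2\!s\,dt^2$.

3) Let $\eta=\eta(n)>0$ be small and let $p$ be large. Put $L=\eta e^R$ and
$\alpha=e^{-L}$. We let the radial coordinate range over $-L\le s\le R$,
with the core at $s=-L$, and give the neighborhood the metric
\[
  ds^2+\sigma_\alpha(s+L)^2du^2+\alpha^2\cosh^2(s+L)\,dt^2 .
\]
It is invariant under the holonomy and locally isometric to $X_\alpha$. On
$[R-1,R]$, the functions $\sigma_\alpha(s+L)$ and $\alpha\cosh(s+L)$ differ
from $\sinh s$ and $\cosh s$ by $O(\eta e^R)$ in the $C^2$ norm. On this
interval we interpolate between the two pairs with a fixed cutoff function.
By \eqref{eq:curv}, the curvature there is $-1+O(\eta)$. So we obtain a
metric on $M_p$ with $-2\le K<0$.

4) The new core has length $e^{-L}\ell_0\le e^{-cp}$. Since
$\sigma_\alpha(s+L)\le Ce^R$ for $s\le R$, the new neighborhood has volume
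at most $Ce^{(n-1)R}$. So the total volume is still at most $Cp^{4n-4}$.
Multiplying the metric tensor by $2$ gives $-1\le K<0$. The volumes tend to
infinity by Theorem~\ref{thm:closed}, and Theorem~\ref{thm:example} is
proved.

\section{Further remarks}

Our answer to Question~\ref{q:closed} is sharp for $h$ and $\lambda_1$, but
not for the systole. Theorems~\ref{thm:closed} and~\ref{thm:example} only
place the best exponent between $1/(4n-4)$ and $1/b$. To reach $1/b$, it
would be enough to embed the tubes of Example~\ref{ex:tube} in closed
negatively curved manifolds with bounded curvature and comparable volume.
We do not know how to do this.

In the proof of Theorem~\ref{thm:closed}, the connected set $M_+$ is
covered by at most $C\vol(M)$ balls of bounded radius. Together with
\eqref{eq:depth}, this shows that Gromov's inequality for the diameter
holds with $q=1$ for all $n\ge4$. For $n=2,3$ one has $b=0$, which agrees
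with the existence of hyperbolic surfaces and $3$-manifolds of bounded
volume with arbitrarily short geodesics.

Finally, the proof of Proposition~\ref{prop:cover} uses only
$-1\le K\le0$, and it does not need $\ell$ to be small. So it applies to
any isometry that translates a geodesic in a Hadamard manifold with these
curvature bounds. In the lower bounds, strict negativity enters only
through Fact~\ref{fact:margulis}.

\begin{thebibliography}{LLNR22}

\bibitem[BGS85]{BGS} W.~Ballmann, M.~Gromov, and V.~Schroeder,
  \emph{Manifolds of nonpositive curvature}, Progress in Mathematics,
  vol.~61, Birkh\"auser, 1985.

\bibitem[BT11]{BT} M.~Belolipetsky and S.~Thomson, \emph{Systoles of
    hyperbolic manifolds}, Algebr. Geom. Topol. \textbf{11} (2011),
  1455--1469.

\bibitem[Bus80]{Buser} P.~Buser, \emph{On Cheeger's inequality
    $\lambda_1\ge h^2/4$}, Geometry of the Laplace operator, Proc. Sympos.
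  Pure Math., vol.~36, Amer. Math. Soc., 1980, pp.~29--77.

\bibitem[BCD93]{BCD} P.~Buser, B.~Colbois, and J.~Dodziuk, \emph{Tubes and
    eigenvalues for negatively curved manifolds}, J. Geom. Anal. \textbf{3}
  (1993), 1--26.

\bibitem[Che70]{Cheeger} J.~Cheeger, \emph{A lower bound for the smallest
    eigenvalue of the Laplacian}, Problems in analysis, Princeton Univ.
  Press, 1970, pp.~195--199.

\bibitem[Gro78]{Gromov} M.~Gromov, \emph{Manifolds of negative curvature},
  J. Differential Geom. \textbf{13} (1978), 223--230.

\bibitem[LLNR22]{LLNR} Y.~Liokumovich, B.~Lishak, A.~Nabutovsky, and
  R.~Rotman, \emph{Filling metric spaces}, Duke Math. J. \textbf{171}
  (2022), 595--632.

\bibitem[Mil76]{Millson} J.~Millson, \emph{On the first Betti number of a
    constant negatively curved manifold}, Ann. of Math. (2) \textbf{104}
  (1976), 235--247.

\bibitem[NPC26]{NPC} \emph{Nonpositive curvature, global invariants, and
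    geometric boundedness}, preprint, arXiv:2612.47807.

\bibitem[Pap20]{Papasoglu} P.~Papasoglu, \emph{Uryson width and volume},
  Geom. Funct. Anal. \textbf{30} (2020), 574--587.

\bibitem[Rez95]{Reznikov} A.~Reznikov, \emph{The volume and the injectivity
    radius of a hyperbolic manifold}, Topology \textbf{34} (1995),
  477--479.

\bibitem[Sch82]{Schoen} R.~Schoen, \emph{A lower bound for the first
    eigenvalue of a negatively curved manifold}, J. Differential Geom.
  \textbf{17} (1982), 233--238.

\end{thebibliography}

\end{document}
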